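\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\newtheorem*{thmA}{Theorem \ref{thm:main1}}
\newtheorem*{corA}{Corollary \ref{cor:northcott}}
\newtheorem*{thmB}{Theorem \ref{thm:main2}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
\newtheorem{nota}[equation]{Notation}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
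\newcommand{\MT}{\mathtt{MT}}
\newcommand{\mfr}{\mathfrak}
\newcommand{\msc}{\mathscr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Faltings heights and integral Mumford--Tate groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $A$ be a principally polarised abelian variety of dimension $g$ over $\Qb\subset\CC$, and let $\Lambda=\mathrm{H}_1(A(\CC),\ZZ)$. Let $G\subset\mathtt{GL}(\Lambda_\QQ)$ be the Mumford--Tate group of $A$. The Zariski closure of $G$ in $\mathtt{GL}(\Lambda)$ is the \emph{integral Mumford--Tate group} $\MT(A)$. For a given $g$ the groups $G_\CC$ fall into finitely many conjugacy classes, but the group scheme $\MT(A)$ is a much finer invariant. Lopuha\"a-Zwakenberg \cite{LZ} showed that it leaves only finitely many possibilities for the \emph{special closure} of $A$, i.e.\ the smallest special subvariety of the moduli space through $A$. We measure its size by the positive integer
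\[
\disc\MT(A):=\big|\det(\tr(X_iX_j))_{i,j}\big|,
\]
where $(X_i)_i$ is a basis of the lattice $\Lie(G)\cap\End(\Lambda)$. Arithmetic work on special subvarieties, starting with \cite{EY}, depends on answers to the following question.

\begin{question}
Which arithmetic invariants of $A$ must be bounded in order to bound $\MT(A)$?
\end{question}

The known answers involve two invariants: the stable Faltings height $h_F(A)$, and the degree of a field of definition. Masser and W\"ustholz \cite{MW} bounded the discriminant of $\End(A)$ by a polynomial in these, and Baldi, Binyamini, Daw and Urbanik \cite{BBDU} have recently done the same for arbitrary Hodge tensors. Such estimates give no finiteness statement by themselves, since bounding both invariants leaves only finitely many $A$. If we bound only the height, then $A$ still ranges over a Zariski dense subset of the moduli space. Our first main result is that the height alone controls the integral Mumford--Tate group. We write $h(A):=\max(1,h_F(A))$, and we let $\Delta_r(A)$ be the discriminant of the lattice of Hodge tensors in $\End(\Lambda)^{\otimes r}$.

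\begin{thmA}
Let $g$ and $r$ be positive integers. There are constants $c(g,r)$ and $c(g)$ such that every principally polarised abelian variety $A$ of dimension $g$ over $\Qb$ satisfies
\[
\log\Delta_r(A)\le c(g,r)\,h(A)\qquad\text{and}\qquad\log\disc\MT(A)\le c(g)\,h(A).
\]
\end{thmA}

The order of growth is optimal, see Example \ref{ex:sharp}. The Theorem gives a Northcott property for special subvarieties. Let $\mathcal{A}_{g,n}$ be the moduli space of principally polarised abelian varieties of dimension $g$ with level $n$ structure, for some $n\ge3$.

\begin{corA}
Let $H\ge1$. The points of $\mathcal{A}_{g,n}(\Qb)$ of Faltings height at most $H$ have only finitely many special closures, and only finitely many integral Mumford--Tate groups up to isomorphism.
\end{corA}

In particular, on any subvariety the points of bounded height that are not Hodge generic are not Zariski dense, and the essential minimum of the height on a special subvariety grows at least like the logarithm of its discriminant (Corollary \ref{cor:essmin}). Lower bounds for the height that ignore the degree have mainly been studied in two situations. For CM abelian varieties they follow from the conjectures of Colmez and Artin \cite{Colmez,Mocz}. Inside one isogeny class, Kisin and Mocz \cite{KM} proved a Northcott property under the Mumford--Tate conjecture. We use none of these conjectures.

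Our method only uses that Hodge tensors are Galois invariant, so it applies to $\ell$-adic Tate tensors as well. This leads to our second main result.

\begin{thmB}
There is a constant $c'(g)$ with the following property. Let $A$ be a principally polarised abelian variety of dimension $g$ over $\Qb$ whose adjoint Mumford--Tate group is $\QQ$-simple. If the field of moduli of $A$ has degree greater than $\exp(c'(g)h(A))$, then the Mumford--Tate conjecture holds for $A$.
\end{thmB}

This complements the open image theorem of Cadoret and Tamagawa \cite{CT}, which concerns points of bounded degree on a curve. We do not prove the Mumford--Tate conjecture in general: Theorem \ref{thm:main2} says nothing about abelian varieties over fields of small degree.

The proofs can be sketched as follows. Let $s$ be a point on a subvariety $V$ of the moduli space, and let $t$ be a Tate tensor at $s$ that does not spread out over $V$. At every place above $\ell$, the tensor $t$ confines the Hodge--Tate filtration of $A_s$ to a proper closed subset of a Grassmannian. We express this condition as the vanishing of a determinant, and we realise that determinant by an isogeny from a fixed power of the universal abelian variety. The result is a modular form of level $\ell$ and bounded weight which is integral at $s$, but which has denominators at many other points of $V$. If $\log\ell$ is large compared to the height of $s$, then Minkowski's theorem and the product formula put $s$ on a hypersurface section of $V$ of degree polynomial in $\ell$. After finitely many such steps $s$ is generic on a subvariety of controlled degree. That subvariety has another generic point whose degree is also controlled, and to this point we apply \cite{BBDU}.

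Several ingredients have classical models. The construction of small integral polynomials goes back to Fekete \cite{Fekete}, and it serves here as an explicit substitute for Zhang's inequality \cite{Zhang}. The relation between isogenies and Hodge--Tate filtrations underlies \cite{Faltings}, and our modular forms are modelled on Scholze's approximations to the Hodge--Tate period map \cite{Scholze}. Writing a polynomial as a determinant is an idea of Valiant \cite{Valiant}.

In section \ref{s:background} we collect what we need on Hodge tensors, heights and monodromy. In section \ref{s:ht} we pass from Tate tensors to isogenies, and in section \ref{s:hyp} we construct the hypersurface. Theorem \ref{thm:main1} and its corollaries are proven in section \ref{s:mt}, and Theorem \ref{thm:main2} in section \ref{s:conj}.

\section{Hodge tensors, heights, and monodromy}\label{s:background}

Throughout we fix $g$ and $r$. The letter $C$, with or without an index, denotes a positive constant that depends only on $g$ and $r$. A constant without an index may change from one occurrence to the next. All abelian varieties are principally polarised.

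\subsection{Lattices of Hodge tensors}

By a \emph{polarised lattice} we mean a torsion-free $\ZZ$-Hodge structure $M$ of weight $0$ with a $\ZZ$-valued polarisation. We write $\disc(M)$ for the absolute value of the determinant of the polarisation; this is a positive integer. The Weil operator is an involution, so $M$ has covolume $\disc(M)^{1/2}$ for the Hodge metric. A sublattice that spans a sub-Hodge structure is again a polarised lattice.

\begin{lem}\label{lem:covol}
Let $T\colon M\to M'$ be a morphism of Hodge structures between polarised lattices, of operator norm at most $b\ge1$. Then $\disc(\ker T)\cdot\disc(TM)\le b^{2\rk M}\disc(M)$.
\end{lem}

\begin{proof}
The covolume of $M$ is the product of those of $\ker T$ and $M/\ker T$, and the isomorphism $M/\ker T\to TM$ multiplies volumes by at most $b^{\rk M}$.
\end{proof}

Let $A$, $\Lambda$ and $G$ be as in the introduction. The form $\tr(XY^\dagger)$, where $\dagger$ is the adjoint for the polarisation, makes $\End(\Lambda)$ a polarised lattice of discriminant $1$. The same then holds for
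\[
L:=\End(\Lambda)^{\otimes r}
\]
and, by the same formula, for $\End(L)$. The Hodge metric on an endomorphism space is the Hilbert--Schmidt metric. The Hodge tensors in $L$ form a positive definite integral lattice, whose discriminant is $\Delta_r(A)$. Its successive minima are at least $1$. By Minkowski's second theorem it therefore contains a $\QQ$-basis $t_1,t_2,\dots$ of the Hodge tensors with
\begin{equation}\label{eq:basis}
\|t_i\|^2\le C\Delta_r(A).
\end{equation}
We will use the following result of Baldi, Binyamini, Daw and Urbanik.

\begin{thm}\label{thm:bbdu}
\emph{(See \cite[Thm.~4.1]{BBDU}.)} If $A$ is defined over a number field $K\subset\CC$, then $\Delta_r(A)\le C\max([K:\QQ],h_F(A))^C$. \qed
\end{thm}

\begin{lem}\label{lem:r0}
There is an $r_0\ge2$, depending only on $g$, such that for every $A$ the group $G$ is the pointwise stabiliser of the Hodge tensors in $\End(\Lambda)^{\otimes r_0}$. For $r=r_0$ one has $\disc\MT(A)\le(2\Delta_r(A))^C$.
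\end{lem}

\begin{proof}
The group $G$ is reductive and contains the homotheties, so it is the stabiliser of its invariants in all the spaces $\End(\Lambda_\QQ)^{\otimes r}$ \cite[Prop.~3.1]{Deligne82}. Finitely many $r$ suffice, and after tensoring with the identity any one large $r$ suffices. How large $r$ must be depends only on the conjugacy class of $G_\CC$, so we need to check that there are finitely many such classes. Decompose $\Lambda_\CC=\bigoplus_iE_i$ into irreducible representations of $G_\CC$. There are finitely many possibilities for the derived Lie algebra together with its representations $E_i$. The centre of $\Lie(G_\CC)$ is spanned by the central components of the derivatives of the $\mathrm{Aut}(\CC)$-conjugates of the Hodge cocharacter. Each of these acts on $E_i$ by a scalar $a_i/\dim E_i$ with $a_i\in\ZZ$ and $|a_i|\le\dim E_i$. This leaves finitely many possibilities for the centre as well.

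Now let $r=r_0$. The lattice $\mfr{G}:=\Lie(G)\cap\End(\Lambda)$ is the kernel of the morphism $X\mapsto(X\cdot t_i)_i$ on $\End(\Lambda)$. It is stable under $\dagger$, so $\disc(\mfr G)=\disc\MT(A)$. The bound follows from \eqref{eq:basis} and Lemma \ref{lem:covol}.
\end{proof}

\subsection{Heights and modular forms}\label{ss:heights}

Absolute values on number fields extend the usual ones on $\QQ$, and sums over the places $v$ of a number field $K$ carry the weights $[K_v:\QQ_v]/[K:\QQ]$. The norm of a tuple is the maximum of the norms of its entries. We also write $h$ for the logarithmic Weil height on projective space.

For an abelian variety $B$ let $\omega_B$ be the line of invariant top forms. At an archimedean place we give it the $L^2$-norm. At a discrete valuation we give it the norm defined by a semi-abelian model over a finite extension. These norms $\|\cdot\|_v$ define the stable Faltings height, which is bounded below in each dimension. Fix a dimension, and a sufficiently divisible integer $k$. By \cite[IV.5.7, V.2, V.4]{FC} there is a tuple $f=(f_i)_i$ of integral Siegel modular forms of weight $k$ such that, with constants depending only on $f$:
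\begin{enumerate}
\item[(i)] $\|f(B)\|_v=1$ at every discrete valuation $v$;
\item[(ii)] $\|f(B)\|_v\ge C^{-1}$ at every archimedean place $v$;
\item[(iii)] $h(f(B))\le Ch(B)$ for every $B$ over $\Qb$.
\end{enumerate}
Property (ii) holds because the $f_i$ have no common zero on the Satake compactification, and $\det\mathrm{Im}(\tau)$ is bounded below on the Siegel fundamental domain. By (i) we have $h(f(B))=kh_F(B)+\sum_{v\mid\infty}\log\|f(B)\|_v$. Together with (ii) and (iii) this gives
\begin{equation}\label{eq:arch}
\sum_{v\mid\infty}\log^+\|f(B)\|_v\le Ch(B),\qquad h(B)\le C\big(1+h(f(B))\big).
\end{equation}

\begin{nota}\label{not:forms}
For the rest of the paper we fix the following objects:
\begin{itemize}
\item the moduli scheme $S=\mathcal{A}_{g,3}$ over $\QQ$ and its minimal compactification $S^*$;
\item the integer $R=R(g,r)$ of Lemma \ref{lem:det} below;
\item a sufficiently divisible even integer $k'$, and $k:=2Rk'$;
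\item a tuple $f$ as above for dimension $2gR$ and weight $k'$;
\item a tuple $z=(z_0,\dots,z_N)$ of forms of weight $k$ on $S$ that embeds $S^*$ in $\PP^N_\QQ$.
\end{itemize}
We let $z$ contain a tuple as above for dimension $g$ and weight $k$, and we scale its other entries so that they are integral over the ring generated by that tuple. Then (i)--(iii) and \eqref{eq:arch} also hold for $z$. For $s\in S(\Qb)$ we write $A_s$, $\Lambda_s$, $L_s$ for the associated objects, and we put $h(s):=h(A_s)$ and $\Delta(s):=\Delta_r(A_s)$.
\end{nota}

\subsection{Subvarieties and their monodromy}

Until Corollary \ref{cor:northcott}, and again in section \ref{s:conj}, a \emph{subvariety} $V\subset S$ is closed, defined over $\QQ$ and irreducible over $\QQ$. We write $e$ for its dimension, and $\delta$ for the degree of its closure $\bar V\subset\PP^N$.

\begin{defn}
Suppose $e\ge1$. A \emph{frame} of $V$ consists of:
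\begin{enumerate}
\item linear forms $x=(x_0,\dots,x_e)$ in $z$, with integer coefficients in $[0,\delta]$ and without common zero on $\bar V$;
\item a nonzero form $D\in\QQ[X_0,\dots,X_e]$ of degree at most $C\delta^2$, such that $V^\circ:=\bar V\cap\{D(x)\ne0\}$ is contained in $S$ and is \'etale over $\PP^e$ via $x$.
\end{enumerate}
\end{defn}

Frames exist. The $x_i$ can be chosen one after the other, each time avoiding at most $\delta$ proper linear subspaces of the space of linear forms. The map $x\colon\bar V\to\PP^e$ is then finite of degree $\delta$. For $D$ we take the product of two forms. The first is the discriminant of the minimal polynomial of a linear form $y$ for which $y/x_0$ generates the extension of function fields. The second is the norm of a form of degree at most $C$ that vanishes on $S^*\setminus S$ but not on $V$.

\begin{defn}
For $\xi\in\PP^e(\Qb)$ we let $\ob(\xi)$ be the least degree of a nonzero form with rational coefficients that vanishes at $\xi$. If $V$ is framed, we call a point $s\in V^\circ(\Qb)$ \emph{generic} if every Hodge tensor in $L_s$ remains a Hodge tensor under parallel transport along all paths in $V^\circ(\CC)$.
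\end{defn}

Given $s\in V^\circ(\Qb)$, we write $V_0$ for the geometric component of $V^\circ$ that contains $s$. We write $\Gamma\subset\mathrm{Sp}(\Lambda_s)$ for the image of $\pi_1(V_0(\CC),s)$, and $\msc R\subset\End(L_s)$ for the ring spanned by $\Gamma$.

\begin{lem}\label{lem:mono}
The ring $\msc R$ spans a sub-Hodge structure of $\End(L_s)$, and $\log\disc(\msc R)\le(2\delta)^C$. Up to sign, $\disc(\msc R)$ is the discriminant of the form $\tr(ab)$ on $\msc R$.
\end{lem}

\begin{proof}
By Deligne's semisimplicity theorem $\msc R_\QQ$ is the commutant of $\End_\Gamma(L_{s,\QQ})$, which is a sub-Hodge structure by the theorem of the fixed part \cite[4.1.2, 4.2.6]{Deligne71}. This gives the first claim. The last claim holds because $\gamma^\dagger=\gamma^{-1}$ for $\gamma\in\Gamma$, so that $\dagger$ preserves $\msc R$.

Using a semialgebraic triangulation, cover $S(\CC)$ once and for all by finitely many open semialgebraic sets $O_i$ on which the local system $\Lambda$ is trivialised. Only finitely many transition matrices occur. The variety $\bar V$ is cut out by forms of degree $\delta$, and over $\mathbb R$ these can be combined into one sum of squares. Hence $V^\circ(\CC)\cap O_i$ is defined by at most $C$ real polynomials of degree at most $C\delta^2$. By the Thom--Milnor bound \cite[Ch.~7]{BPR} it has at most $(2\delta)^C$ connected components. Form the graph whose vertices are these components, for all $i$, and whose edges are the components of their pairwise intersections. Then $\Gamma$ consists of the products of transition matrices along closed walks from a vertex containing $s$. The fundamental group of a connected graph with $m$ vertices is generated by closed walks of length less than $2m$. So in a suitable basis $\Gamma$ is generated by a symmetric set of matrices with entries at most $\exp((2\delta)^C)$. Products of at most $(\rk L)^2$ generators span $\msc R_\QQ$. Thus $\msc R$ has a sublattice of finite index on which $\tr(ab)$ has discriminant at most $\exp((2\delta)^C)$.
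\end{proof}

\section{Hodge--Tate filtrations and isogenies}\label{s:ht}

In this section we show that a Tate tensor can be detected by the effect of certain isogenies on invariant differentials. Let $\ell$ be an odd prime. We write $\msc O$ for the ring of integers of $\CC_\ell$, and we normalise its valuation by $\mathrm{v}(\ell)=1$.

\subsection{The Hodge--Tate filtration}

Let $F$ be a $g$-dimensional subspace of a $2g$-dimensional vector space $E$ over any field. Choose a cocharacter $\mu$ with weight $1$ on $F$ and weight $0$ on a complement. We write $\Fil^0(F)\subset\End(E)^{\otimes r}$ for the sum of the weight spaces of nonnegative weight. It does not depend on the complement.

Now let $A$ be an abelian variety over $\Qb$, and let $\rho\colon\Qb\to\CC_\ell$ be an embedding. We identify $\Lambda\otimes\ZZ_\ell$ with the Tate module of $A$, and hence with that of $\rho A$. The Hodge--Tate decomposition of $\rho A$ gives a subspace $F_\rho\cong\Lie(\rho A)(1)$ of $\Lambda\otimes\CC_\ell$ with a canonical complement, and so a cocharacter $\mu_\rho$ as above. We put $F_\rho^+:=F_\rho\cap(\Lambda\otimes\msc O)$, and we write $\bar F_\rho\subset\Lambda\otimes\bar\FF_\ell$ for its reduction.

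A \emph{Tate tensor} is an element of $L\otimes\QQ_\ell$ that is fixed by the absolute Galois group of some number field over which $A$ is defined. Since $\CC_\ell(i)$ has no nonzero Galois invariants for $i\neq0$ \cite{Tate}, the subspace $F_\rho$ is Lagrangian and every Tate tensor is fixed by $\mu_\rho$. In particular, \emph{a Tate tensor lies in $\Fil^0(F_\rho)$ for every $\rho$}.

Hodge tensors on $A$ are absolute Hodge \cite[Thm.~2.11]{Deligne82}. So they are Tate tensors, and their de Rham realisations are defined over $\Qb$. By Blasius \cite[Thm.~0.3]{Blasius} the two realisations correspond under the $\ell$-adic comparison isomorphism for every $\rho$. We use this in the following form.

\begin{thm}\label{thm:blasius}
The cocharacter $\mu_\rho$ factors through $G_{\CC_\ell}$. Let $U$ be a sub-Hodge structure of a tensor power of $\End(\Lambda_\QQ)$, let $E$ be a number field of Hodge endomorphisms of $U$, and let $\tau\colon E\to\Qb$. Then the multiplicities of the weights of $\mu_\rho$ on the $\rho\tau$-eigenspace of $U\otimes\CC_\ell$ are the Hodge numbers of the $\tau$-eigenspace of $U_\CC$. \qed
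\end{thm}

\begin{lem}\label{lem:strict}
Let $U$ be the image of an idempotent endomorphism of $L\otimes\ZZ_\ell$ that commutes with $\mu_\rho$. If $\mu_\rho$ has a negative weight on $U\otimes\CC_\ell$, then $U/\ell U\not\subset\Fil^0(\bar F_\rho)$.
\end{lem}

\begin{proof}
The space $\Fil^0(\bar F_\rho)$ is the reduction of the direct summand $\Fil^0(F_\rho)\cap(L\otimes\msc O)$. The idempotent preserves this summand, and its restriction has rank less than $\rk U$.
\end{proof}

\begin{lem}\label{lem:isog}
Let $\varphi\colon A\to B$ be an isogeny of abelian varieties of dimension $m$ over $\Qb$. Let $\lambda$ be the valuation at $\rho$ of the determinant of $\varphi$ on the Lie algebras of the semi-abelian models. Let $\lambda'$ be the valuation of the determinant of $F^+_\rho(A)\to F^+_\rho(B)$. Then $|\lambda-\lambda'|\le m/(\ell-1)$.
\end{lem}

\begin{proof}
Let $\msc A$ be a semi-abelian model of $\rho A$ over the ring of integers of an $\ell$-adic field. The finite parts of the $\msc A[\ell^n]$ form an $\ell$-divisible group with Lie algebra $\Lie(\msc A)$, whose Tate module is saturated in that of $A$. The integral Hodge--Tate sequence of an $\ell$-divisible group is a complex whose cohomology is killed by $\ell^{1/(\ell-1)}$ \cite[Thm.~II.1.1]{Fargues}. So there is a functorial injection $\Lie(\msc A)\otimes\msc O(1)\to F^+_\rho(A)$ whose determinant has valuation between $0$ and $m/(\ell-1)$. The same holds for $B$.
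\end{proof}

\subsection{From tensors to subgroups}

\begin{lem}\label{lem:det}
There is an integer $R=R(g,r)$ with the following property. For every prime $\ell>2r$ and every $t\in\End(\ZZ_\ell^{2g})^{\otimes r}$ there is a set $\mathcal M$ of at most $C$ direct summands $M\subset(\ZZ_\ell^{2g})^R$ of rank $gR$, such that for every field $\KK$ over $\ZZ_\ell$ and every $g$-dimensional $F\subset\KK^{2g}$:
\begin{enumerate}
\item if $t\in\Fil^0(F)$, then $M_\KK\cap F^R\ne0$ for all $M\in\mathcal M$;
\item if $t\notin\Fil^0(F)$ and $\KK$ has characteristic $\ell$, then $M_\KK\cap F^R=0$ for some $M\in\mathcal M$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ZZ_\ell^{2g}=X\oplus Y$ be one of the decompositions into two coordinate subspaces of rank $g$. The $F$ with $F\cap X_\KK=0$ are the graphs $F_\tau$ of the linear maps $\tau\colon Y_\KK\to X_\KK$, and these charts cover the Grassmannian. We have $F_\tau=(1+\tau)Y_\KK$, so $t\in\Fil^0(F_\tau)$ if and only if $(1-\tau)\cdot t\in\Fil^0(Y_\KK)$. This amounts to the vanishing of at most $C$ polynomials $p(\tau)$ over $\ZZ_\ell$, of degree at most $2r$. For each chart and each such $p$ that is nonzero modulo $\ell$, we will construct an $M$ such that
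\[
M_\KK\cap F^R=0\quad\Longleftrightarrow\quad F=F_\tau\text{ for some $\tau$ with }p(\tau)\ne0.
\]
The set of these $M$ then has both required properties.

Since $\ell>2r$, there is a $\tau_0$ over $\ZZ_\ell$ for which $p(\tau_0)$ is a unit. Put $\theta=\tau-\tau_0$, and write $p(\tau)/p(\tau_0)=1-\sum_mc_m\,m(\theta)$, where $m$ runs over all monomials of degree between $1$ and $2r$. Write each monomial as $m=\theta_{i_1j_1}\cdots\theta_{i_nj_n}$, with $n$ and the indices depending on $m$. Take one copy of $\ZZ_\ell^{2g}$ for each pair $(m,a)$ with $1\le a\le n$. Write a vector in this copy as $x_{m,a}+(1+\tau_0)y_{m,a}$ with $x_{m,a}\in X$ and $y_{m,a}\in Y$; it lies in $F_\tau$ if and only if $x_{m,a}=\theta y_{m,a}$. Let $(\varepsilon_j)_j$ be the standard basis of $Y$, and put $w:=\sum_mc_m(x_{m,n})_{i_n}$. Define $M'$ by the equations
\[
y_{m,1}=w\,\varepsilon_{j_1},\qquad y_{m,a+1}=(x_{m,a})_{i_a}\,\varepsilon_{j_{a+1}}\quad(1\le a<n).
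\]
This is the graph of a linear map from the $x$-coordinates to the $y$-coordinates, so it is a direct summand of half rank. If we also impose $x_{m,a}=\theta y_{m,a}$, then all coordinates are determined by $w$, and the only remaining equation is $w=w\sum_mc_m\,m(\theta)$. There is a nonzero solution if and only if $p(\tau)=0$. Finally we add one more copy of $\ZZ_\ell^{2g}$ and put $M:=M'\oplus X$, which takes care of the $F$ outside the chart. The number of copies is $R=1+\sum_m\deg m$.
\end{proof}

Suppose now that $\ell\equiv1\pmod4$ and $\ell>\max(2r,8gR)$, and fix $t$ and $\mathcal M$ as in the Lemma. Let $S(\ell)\to S$ be the finite \'etale cover over $\QQ$ that parametrises symplectic similitudes $\beta\colon\FF_\ell^{2g}\to A[\ell]$. Let $I$ and $I'$ be the two isotropic lines of the sum of squares on $\FF_\ell^2$. For $M\in\mathcal M$ with reduction $\bar M$, the subspace
\[
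\msc K_M:=(\bar M\otimes I)\oplus(\bar M^\perp\otimes I')\subset(\FF_\ell^{2g})^R\otimes\FF_\ell^2=(\FF_\ell^{2g})^{2R}
\]
is Lagrangian. Over $S(\ell)$ we therefore have an isogeny $\varphi\colon A^{2R}\to B:=A^{2R}/\beta(\msc K_M)$, and $B$ is principally polarised. With $f$ as in Notation \ref{not:forms}, we define
\[
u_{M,i}:=\ell^{-k'/2}\,\varphi^*f_i(B)\in\mathrm H^0(S(\ell),\omega^{k}).
\]

\begin{prop}\label{prop:forms}
Let $w=(s,\beta)\in S(\ell)(\Qb)$.
\begin{enumerate}
\item Suppose $\beta$ lifts to an isomorphism $\ZZ_\ell^{2g}\to\Lambda_s\otimes\ZZ_\ell$ that sends $t$ to a Tate tensor. Then $\|u_{M,i}(w)\|_v\le1$ for all $M$, all $i$ and all finite places $v$.
\item Suppose $\beta(t\bmod\ell)\notin\Fil^0(\bar F_\rho)$. Then $\|u_{M,i}(w)\|_\rho\ge\ell^{1/2}$ for some $M$ and $i$.
\item One has $\sum_{v\mid\infty}\log^+\|u_{M,i}(w)\|_v\le C(h(s)+\log\ell)$ for all $M$ and $i$.
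\end{enumerate}
\end{prop}

\begin{proof}
For an embedding $\rho$ let $\lambda$ and $\lambda'$ be as in Lemma \ref{lem:isog}. Then $|\lambda-\lambda'|\le1/4$, and property (i) gives $\max_i\|u_{M,i}(w)\|_\rho=\ell^{k'(1/2-\lambda)}$.
\begin{enumerate}
\item Away from $\ell$ this holds because $\varphi$ extends to the semi-abelian models. For any $\rho$ we have $t\in\Fil^0(F_\rho)$. By Lemma \ref{lem:det}.1 there is a primitive vector $y\in(M\otimes\msc O)\cap F_\rho^R$. Let $\iota\in\ZZ_\ell^2$ lift a generator of $I$. Then $y\otimes\iota$ is primitive in $F^+_\rho(A_s^{2R})$, and it is divisible by $\ell$ in $F_\rho^+(B)$. Hence $\lambda'\ge1$ and $\lambda\geq3/4$.
\item By Lemma \ref{lem:det}.2 there is an $M$ such that $\bar M$ is complementary to $\bar F_\rho^R$. Since $\bar F_\rho^R$ is Lagrangian, the same holds for $\bar M^\perp$. So $\msc K_M$ is complementary to $\bar F_\rho^{2R}$. The quotient $F^+_\rho(B)/F^+_\rho(A_s^{2R})$ is the intersection of $\msc K_M\otimes\msc O/\ell$ with $F^+_\rho(A_s^{2R})/\ell$, and this is zero by Nakayama's lemma. Hence $\lambda'=0$ and $\lambda\le1/4$. We conclude since $k'\ge2$.
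\item At an archimedean place $\varphi^*$ multiplies norms by $(\deg\varphi)^{k'/2}$. Furthermore $h_F(B)\le2Rh_F(A_s)+\frac12\log\deg\varphi$ \cite[Lem.~5]{Faltings}. Now apply \eqref{eq:arch} to $B$. \qedhere
\end{enumerate}
\end{proof}

\section{Tate tensors and hypersurfaces}\label{s:hyp}

The aim of this section is to prove the following Proposition, on which both main results rest. For each prime $\ell$ we fix an embedding $\rho_0\colon\Qb\to\CC_\ell$, and we give $\Gal(\Qb/\QQ)$ its Haar probability measure.

\begin{prop}\label{prop:key}
There is a constant $C_0$ with the following property. Let $V$ be a framed subvariety, let $s\in V^\circ(\Qb)$, and let $\ell\equiv1\pmod4$ be a prime with $\log\ell\ge C_0(h(s)+\log2\delta)$. Let $t\in L_s\otimes\ZZ_\ell$ be a Tate tensor, and let $\bar U\subset L/\ell L$ be the local system on $V_0$ spanned by the $\Gamma$-orbit of $t\bmod\ell$. Suppose that for every $s'\in V_0(\Qb)$ the set
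\[
\Big\{\sigma\in\Gal(\Qb/\QQ):\bar U_{s'}\not\subset\Fil^0\big(\bar F_{\rho_0\sigma}(A_{s'})\big)\Big\}
\]
has measure at least $1/(4g^2)$. Then $\ob(x(s))\le\ell^C$.
\end{prop}

We first prove a lemma on polynomials with a large leading coefficient.

\begin{lem}\label{lem:fekete}
Let $P\in\ZZ[X_0,\dots,X_e,T]$ be a primitive irreducible form of degree $d$ in which $T^d$ has coefficient $a\ne0$. Let $(x,u)\in\Qb^{e+1}\times\Qb$ be a zero of $P$ with $x\ne0$. Let $m_{\mathrm f}$ and $m_\infty$ be the sums of $\log^+(|u|_v/|x|_v)$ over the finite and the infinite places, respectively. If
\[
\log|a|>2^{e+1}(e+1)\,d\,\big(h(x)+m_{\mathrm f}+e+2\big),
\]
then $\ob(x)\le d^2(m_\infty+2)$.
\end{lem}

\begin{proof}
Let $n:=\lceil d\max(2,m_\infty)\rceil$. Let $\mathcal F_n$ be the module of integral forms of degree $n$ in $X_0,\dots,X_e,T$, and let $\mathcal F'\subset\mathcal F_n$ consist of those of degree less than $d$ in $T$. Put $n_1:=\rk\mathcal F_{n-d}=\binom{n-d+e+1}{e+1}$ and $n_2:=\rk\mathcal F'\le d\binom{n+e}{e}$. Since $n-d\ge n/2$ we have
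\[
\frac{n_1}{n_2}\ge\frac{n}{2^{e+1}(e+1)d}.
\]
If we order the monomials by their degree in $T$, we see that $\mathcal F'\oplus P\mathcal F_{n-d}$ has index $|a|^{n_1}$ in $\mathcal F_n$. Taking the remainder on division by $P$ gives a map $\mathcal F_n\to\mathcal F'\otimes\QQ$. It is the identity on $\mathcal F'$, and by Gauss's lemma its kernel is $P\mathcal F_{n-d}$. Its image is therefore a lattice of covolume $|a|^{-n_1}$. By Minkowski's theorem there is a $\Phi\in\mathcal F_n$ whose remainder $\Phi'$ is nonzero and has all coefficients at most $|a|^{-n_1/n_2}$ in absolute value.

Let $\alpha:=\Phi(x,u)=\Phi'(x,u)$, and suppose that $\alpha\ne0$. We estimate $\alpha$ by means of $\Phi$ at the finite places, and by means of $\Phi'$ at the infinite places. The product formula gives
\[
0\le nh(x)+nm_{\mathrm f}+dm_\infty+\log n_2-\frac{n_1}{n_2}\log|a|.
\]
As $dm_\infty\le n$ and $\log n_2\le(e+1)n$, this contradicts the hypothesis. So $\alpha=0$. The forms $P$ and $\Phi'$ are coprime, so their resultant with respect to $T$ is a nonzero rational form of degree $dn$. It vanishes at $x$.
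\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Choose a symplectic basis of $\Lambda_s$. It gives a point $w_0=(s,\beta_0)\in S(\ell)(\Qb)$, and it lets us regard $t$ as an element of $\End(\ZZ_\ell^{2g})^{\otimes r}$. If $C_0$ is large, then the forms $u_{M,i}$ of the previous section are defined. Let $W$ be the connected component, over $\QQ$, of the preimage of $V^\circ$ in $S(\ell)$ that contains $w_0$. It is finite \'etale over $\PP^e\setminus\{D=0\}$, of degree at most $\delta\ell^{4g^2}$. Choose a primitive $\xi\in\ZZ^{e+1}$ with $D(\xi)\ne0$, and let $W_\xi\subset W(\Qb)$ be the fibre over $\xi$.

\emph{Step 1: one of the forms has many denominators on $W_\xi$.} We say that $w=(s',\beta)$ is \emph{transversal at $\rho$} if $\beta(t\bmod\ell)\notin\Fil^0(\bar F_\rho(A_{s'}))$. Let $W_0$ be the geometric component of $W$ through $w_0$. Its points over $s'\in V_0(\Qb)$ are the parallel transports of $\beta_0$, and they form one orbit under monodromy. Suppose that $\bar U_{s'}\not\subset\Fil^0(\bar F_\rho(A_{s'}))$. Identify the fibres at $s$ and $s'$ along a path, and choose $\gamma_1,\dots,\gamma_m\in\Gamma$ such that the $\gamma_jt$ form a basis of $\bar U_{s'}$. For every $\gamma\in\Gamma$ the $\gamma\gamma_jt$ form a basis too, so one of them lies outside $\Fil^0(\bar F_\rho(A_{s'}))$. Hence a proportion at least $1/m\ge1/\rk L$ of the points of $W_0$ over $s'$ is transversal at $\rho$.

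A point $\sigma w$ is transversal at $\rho_0$ if and only if $w$ is transversal at $\rho_0\sigma$. The Galois group permutes the geometric components of $W$ transitively. So if $\sigma$ and $w\in W_0(\Qb)\cap W_\xi$ are chosen uniformly, then $\sigma w$ is uniformly distributed in $W_\xi$. By the hypothesis, a proportion at least $1/(4g^2\rk L)$ of $W_\xi$ is transversal at $\rho_0$. There are at most $C$ pairs $(M,i)$. By Proposition \ref{prop:forms}.2 one form $u=u_{M,i}$ therefore satisfies
\begin{equation}\label{eq:large}
\|u(w)\|_{\rho_0}\ge\ell^{1/2}\quad\text{for a proportion at least $C^{-1}$ of the }w\in W_\xi.
\end{equation}

\emph{Step 2: the equation of $u$ has a large leading coefficient.} Let $v$ be a discrete valuation of the function field of $W$ that is trivial on $\QQ$. The isogeny $\varphi$ extends to the semi-abelian models at $v$, so $\|u\|_v\le1=\|z\|_v=\|x\|_v$. The last equality holds because $x$ has no zero on $\bar V$. It follows that $u$ is integral over $\QQ[x_0,\dots,x_e]$. Scale its minimal polynomial to a primitive form $P\in\ZZ[X_0,\dots,X_e,T]$. It has degree $d\le\delta\ell^{4g^2}$, and the coefficient $a$ of $T^d$ is nonzero.

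At each $w\in W_\xi$ trivialise $\omega^k$ so that $x(w)=\xi$. The characteristic polynomial of $u$ is a power of $P/a$, so the numbers $u(w)$ are the roots $u_1,\dots,u_d$ of $P(\xi,T)\in\ZZ[T]$, each repeated equally often. Since $\xi$ is primitive and $\|x(w)\|_{\rho_0}\le1$, we have $|u(w)|_{\rho_0}\ge\|u(w)\|_{\rho_0}$. Gauss's lemma gives $|a|_\ell\prod_j\max(1,|u_j|_{\rho_0})\le1$. From \eqref{eq:large} we conclude that
\begin{equation}\label{eq:leading}
\log|a|\ge C^{-1}d\log\ell.
\end{equation}

\emph{Step 3: evaluation at $w_0$.} We apply Lemma \ref{lem:fekete} to the zero $(x(s),u(w_0))$ of $P$. At $s$ the terms $\log(\|z\|_v/\|x\|_v)$ are nonnegative for finite $v$, and at least $-C\log2\delta$ for infinite $v$. Their sum is $h(z(s))-h(x(s))$, and $0\le h(x(s))$ and $h(z(s))\le Ch(s)$. Hence
\[
h(x(s))+\sum_v\log^+\big(\|z\|_v/\|x\|_v\big)\le C(h(s)+\log2\delta).
\]
By Proposition \ref{prop:forms}.1 we have $\|u(w_0)\|_v\le\|z\|_v$ at all finite places. This gives
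\[
h(x(s))+m_{\mathrm f}\le C(h(s)+\log2\delta),
\]
a bound that does not involve $\ell$. By \eqref{eq:leading} the hypothesis of Lemma \ref{lem:fekete} holds if $C_0$ is large enough. Finally, Proposition \ref{prop:forms}.3 and property (ii) give $m_\infty\le C\log\ell$. So $\ob(x(s))\le d^2(m_\infty+2)\le\ell^C$.
\end{proof}

\begin{rem}\label{rem:prime}
We will need $\ell$ to be prime to a given positive integer $m$. For large $X$, the product of the primes $\ell\equiv1\pmod4$ in $[X,2X]$ exceeds $\exp(X/3)$. So there is a prime $\ell\nmid m$ that satisfies the conditions of Proposition \ref{prop:key} and has $\ell\le(2\delta\exp h(s))^C+C\log m$.
\end{rem}

\section{Integral Mumford--Tate groups}\label{s:mt}

In this section we prove our first main result.

\begin{thm}\label{thm:main1}
Let $g$ and $r$ be positive integers. There are constants $c(g,r)$ and $c(g)$ such that every principally polarised abelian variety $A$ of dimension $g$ over $\Qb$ satisfies
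\[
\log\Delta_r(A)\le c(g,r)\,h(A)\qquad\text{and}\qquad\log\disc\MT(A)\le c(g)\,h(A).
\]
\end{thm}

For $s\in S(\Qb)$ we put
\[
\mathrm B(s):=\exp(h(s))\cdot\log(3\Delta(s))>2.
\]
We will show that $\Delta(s)\le\mathrm B(s)^C$. This suffices, because $\Delta(s)$ enters the right hand side only through its logarithm.

\subsection{Generic points}

\begin{prop}\label{prop:nongeneric}
There is a constant $C_1$ with the following property. If $V$ is a framed subvariety and $s\in V^\circ(\Qb)$ is not generic, then $\ob(x(s))\le(\delta\,\mathrm B(s))^{C_1}$.
\end{prop}

\begin{proof}
One of the tensors $t=t_i$ of \eqref{eq:basis} does not remain Hodge under parallel transport. By Lemma \ref{lem:mono} the map $\msc R\to L_s$, $a\mapsto at$, is a morphism of Hodge structures, and its norm is at most $\|t\|$. Let $U:=\msc Rt$ be its image. Lemmas \ref{lem:covol} and \ref{lem:mono} give
\[
\log\disc(U)\le(2\delta)^C+C\log(3\Delta(s)).
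\]
The orthogonal projector onto $U_\QQ$ is invariant under $\Gamma$ and is a Hodge tensor at $s$. By the theorem of the fixed part it is a Hodge tensor everywhere on $V_0$, so $U$ defines a subvariation of Hodge structures. Its Hodge numbers are constant. It is not of type $(0,0)$, by the choice of $t$.

By Remark \ref{rem:prime} we can choose a prime $\ell\le(\delta\,\mathrm B(s))^C$ as in Proposition \ref{prop:key} that does not divide $\disc(U)$. Then $L\otimes\ZZ_\ell$ is the orthogonal direct sum of $U\otimes\ZZ_\ell$ and its complement, and $\bar U=U/\ell U$. Let $s'\in V_0(\Qb)$, and let $\rho$ be any embedding. By Theorem \ref{thm:blasius} the projector commutes with the cocharacter $\mu_\rho$ of $A_{s'}$. By the same Theorem and Hodge symmetry, $\mu_\rho$ has a negative weight on $U_{s'}\otimes\CC_\ell$. Lemma \ref{lem:strict} now shows that $\bar U_{s'}\not\subset\Fil^0(\bar F_\rho(A_{s'}))$. Since $t$ is a Tate tensor, Proposition \ref{prop:key} applies.
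\end{proof}

The next Lemma produces a subvariety on which a given point is generic.

\begin{lem}\label{lem:chain}
Let $b\ge1$. There is a constant $b'$, depending only on $g$, $r$ and $b$, such that every $s\in S(\Qb)$ lies on a subvariety $V$ with $\delta\le\mathrm B(s)^{b'}$ for which one of the following holds:
\begin{enumerate}
\item $V$ has dimension $0$, so that $\delta=[\QQ(s):\QQ]$;
\item $V$ has a frame with $\ob(x(s))>(\delta\,\mathrm B(s))^b$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with the component of $S$ that contains $s$. Suppose $V$ has positive dimension and satisfies neither condition, and choose a frame. There is a rational form in $x$ of degree at most $(\delta\,\mathrm B(s))^b$ that vanishes at $s$ and not on $V$. Replace $V$ by a component through $s$ of its zero locus on $V$. The dimension drops by one, and by B\'ezout's theorem the new degree is at most $(\delta\,\mathrm B(s))^{b+1}$. This can happen at most $\dim S$ times.
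\end{proof}

On such a subvariety we can exchange $s$ for a point of controlled degree.

\begin{lem}\label{lem:small}
Let $V$ be a framed subvariety, and let $s\in V^\circ(\Qb)$ satisfy $\ob(x(s))>2\delta^2$. Then for every $\Theta\ge\max(2,\deg D)$ there is an $s'\in V_0(\Qb)$ with
\[
\ob(x(s'))>\Theta,\qquad[\QQ(s'):\QQ]\le\delta\,\Theta^C,\qquad h(s')\le C(h(s)+\log2\delta).
\]
\end{lem}

\begin{proof}
Put $\eta:=h(s)+\log2\delta$. Fix a coordinate $z_j$, and let $P\in\ZZ[X_0,\dots,X_e,T]$ be its primitive minimal polynomial over $\QQ[x]$. This is a form of degree $d\le\delta$ in which $T^d$ occurs. We first bound the sum $\|P\|_1$ of the absolute values of its coefficients.

Let $\mathcal E$ be the space of rational forms of degree $2d$ that vanish at $(x,z_j)(s)$. Each of them is divisible by $P$. Indeed, its norm would otherwise be a nonzero form of degree $2d^2$ vanishing at $x(s)$. So $\mathcal E$ has dimension $n_1=\binom{d+e+1}{e+1}$, in a space of dimension $n_0=\binom{2d+e+1}{e+1}\le2^{e+1}n_1$. The annihilator of $\mathcal E\otimes\Qb$ is spanned by the Galois conjugates of the vector of monomials in $(x,z_j)(s)$, and this vector has height at most $Cd\eta$. Hence $\mathcal E$ has height at most $Cn_0d\eta$ \cite[\S2.8]{BG}. By Siegel's lemma \cite[\S2.9]{BG} it contains a nonzero integral form $\Phi$ with $\log\|\Phi\|_1\le Cd\eta$. Since $P$ divides $\Phi$ over $\ZZ$, comparing Mahler measures \cite[\S1.6]{BG} gives $\log\|P\|_1\le Cd\eta$.

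Choose distinct primes $q_1,\dots,q_e$ with $\Theta+1<q_i\le C\Theta$, and let $\xi=(1,\zeta_1,\dots,\zeta_e)$, where $\zeta_i$ is a root of unity of order $q_i$. The fields $\QQ(\zeta_i)$ are linearly disjoint and have degree greater than $\Theta$, so $\ob(\xi)>\Theta$. In particular $D(\xi)\ne0$, and the fibre of $V^\circ$ over $\xi$ consists of $\delta$ points of degree at most $\delta\,\Theta^C$. The values of $z_j/x_0$ on this fibre are the roots of $P(\xi,T)$, each repeated $\delta/d$ times. The sum of the heights of these $d$ roots is at most $\log\|P\|_1$. So the average height of $z_j/x_0$ on the fibre is at most $C\eta$. Summing over $j$, we find a point $s'$ in the fibre with $h(z(s'))\le C\eta$, and then $h(s')\le C\eta$ by \eqref{eq:arch}. A suitable Galois conjugate of $s'$ lies on $V_0$, and it satisfies the same three inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
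Write $A=A_s$ with $s\in S(\Qb)$. Take $b\ge C_1$ so large that $(2\delta)^b\ge\max(2\delta^2,\deg D)$ for all framed subvarieties, and let $V$ be as in Lemma \ref{lem:chain}. Put $\Xi:=\delta\exp(h(s))$, so that $2<\Xi\le\mathrm B(s)^C$. We claim that $\Delta(s)\le\Xi^C$.

If $V$ has dimension $0$, this is Theorem \ref{thm:bbdu}. Otherwise $s$ lies in $V^\circ$, and it is generic by Proposition \ref{prop:nongeneric}. For $\Theta\ge\max(\Xi,\deg D)$ let $s'$ be as in Lemma \ref{lem:small}. Then $\exp(h(s'))\le\Xi^C$, and Theorem \ref{thm:bbdu} gives $\Delta(s')\le\Theta^C$. Hence
\[
(\delta\,\mathrm B(s'))^{C_1}\le(\Xi\log\Theta)^{C_2}
\]
for a constant $C_2$ that does not depend on $\Theta$. Take $\Theta=\Xi^{C_3}$, with $C_3$ so large that the right hand side is at most $\Theta$. Since $\ob(x(s'))>\Theta$, Proposition \ref{prop:nongeneric} shows that $s'$ is generic too. Both points lie on $V_0$, so parallel transport gives an isometry between their lattices of Hodge tensors. Thus $\Delta(s)=\Delta(s')\le\Xi^C$, as claimed.

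We have shown that $\log\Delta(s)\le Ch(s)+C\log\log(3\Delta(s))$, and this implies $\log\Delta(s)\le Ch(s)$. The second inequality follows by taking $r=r_0$ and applying Lemma \ref{lem:r0}.
\end{proof}

\begin{exa}\label{ex:sharp}
Fix an elliptic curve $E$ without complex multiplication, let $E'$ be its quotient by a cyclic subgroup of order $m$, and let $A=E\times E'$. Then $h_F(A)\le2h_F(E)+\frac12\log m$. The Lie algebra of $\MT(A)$ is an Eichler order of level $m$ in $\mathrm{Mat}_2(\QQ)$, acting diagonally, so $\disc\MT(A)=16m^2$. Hence the factor $h(A)$ in Theorem \ref{thm:main1} cannot be replaced by a function that is $o(h(A))$.
\end{exa}

\subsection{Special subvarieties}

\begin{cor}\label{cor:northcott}
Let $H\ge1$. The points of $\mathcal{A}_{g,n}(\Qb)$ of Faltings height at most $H$ have only finitely many special closures, and only finitely many integral Mumford--Tate groups up to isomorphism.
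\end{cor}

\begin{proof}
Take $r=r_0$, and let $s$ be such a point. By Theorem \ref{thm:main1}, the tensors of \eqref{eq:basis}, completed by zeroes, form an integral Hodge class $\mathbf t\in L_s^{\oplus\rk L}$ whose norm is bounded in terms of $g$ and $H$. By Cattani, Deligne and Kaplan \cite[Thm.~1.1]{CDK}, the pairs consisting of a point and an integral Hodge class of bounded norm form an algebraic variety. So they have finitely many connected components. By Lemma \ref{lem:r0} the stabiliser of $\mathbf t$ is the Mumford--Tate group of $A_s$. Hence the component through $(s,\mathbf t)$ maps onto the special closure of $s$. It also determines the pair $(\Lambda_s,\mathbf t)$ up to isomorphism, and with it $\MT(A_s)$.
\end{proof}

Let $Z\subset\mathcal A_{g,n}$ be an irreducible closed subvariety over $\Qb$. A point of $Z$ is \emph{Hodge generic} if its special closure contains $Z$. All such points have the same integral Mumford--Tate group, which we denote by $\mathtt{GMT}(Z)$ as in \cite{LZ}.

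\begin{cor}\label{cor:essmin}
Let $H\ge1$. The points of $Z(\Qb)$ of Faltings height at most $H$ that are not Hodge generic are not Zariski dense in $Z$. If the points of height at most $H$ are Zariski dense in $Z$, then $\log\disc\mathtt{GMT}(Z)\le c(g)H$.
\end{cor}

\begin{proof}
By Corollary \ref{cor:northcott} the first set lies in finitely many special subvarieties that do not contain $Z$. So under the second hypothesis there is a Hodge generic point of height at most $H$, and we apply Theorem \ref{thm:main1} to it.
\end{proof}

\section{The Mumford--Tate conjecture}\label{s:conj}

Let $G_\ell$ be the identity component of the Zariski closure of the image of the $\ell$-adic Galois representation of $A$. By \cite{Deligne82} it is contained in $G_{\QQ_\ell}$, and the Mumford--Tate conjecture asserts that the two are equal for all $\ell$. We will use three known facts:
\begin{itemize}
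\item $G_\ell$ is reductive, with commutant $\End(A)\otimes\QQ_\ell$ \cite{Faltings};
\item $G_\ell$ and $G_{\QQ_\ell}$ have the same connected centre \cite[Thm.~1.3.1]{Vasiu};
\item equality for one $\ell$ implies equality for all $\ell$ \cite[Thm.~4.3]{LP}.
\end{itemize}

\begin{thm}\label{thm:main2}
There is a constant $c'(g)$ with the following property. Let $A$ be a principally polarised abelian variety of dimension $g$ over $\Qb$ whose adjoint Mumford--Tate group is $\QQ$-simple. If the field of moduli of $A$ has degree greater than $\exp(c'(g)h(A))$, then the Mumford--Tate conjecture holds for $A$.
\end{thm}

In this section we take $r=r_0$. The Theorem will follow from an analogue of Proposition \ref{prop:nongeneric}.

\begin{prop}\label{prop:fake}
There is a constant $C_4$ with the following property. Let $V$ be a framed subvariety and let $s\in V^\circ(\Qb)$ be generic. Suppose that the adjoint Mumford--Tate group of $A_s$ is $\QQ$-simple, and that the Mumford--Tate conjecture fails for $A_s$. Then $\ob(x(s))\le(\delta\,\mathrm B(s))^{C_4}$.
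\end{prop}

\begin{proof}
Since $s$ is generic, $\Gamma$ preserves the positive definite lattice of Hodge tensors in $L_s$. It acts trivially modulo $3$, and hence trivially. So $\Gamma\subset G(\QQ)$, and $G$ is the generic Mumford--Tate group on $V_0$. The group $\Gamma$ is infinite because $V_0$ has positive dimension. The identity component of its Zariski closure is normal in $G^{\mathrm{der}}$ \cite[\S5, Thm.~1]{Andre}. As $G^{\mathrm{ad}}$ is $\QQ$-simple, the image of $\Gamma$ in $G^{\mathrm{ad}}$ is Zariski dense.

\emph{Step 1: the choice of $\ell$.} Let $\mfr G$ be as in Lemma \ref{lem:r0}, and let $\mfr C$ be the image of the bracket $\mfr G\otimes\mfr G\to\End(\Lambda_s)$. This is a lattice in $\mfr c:=\Lie(G^{\mathrm{der}})$. Put $L':=\mfr C\otimes\mfr C\otimes\mathrm{id}^{\otimes(r-2)}\subset L_s$. It is stable under $\Gamma$, and $G$ acts on $L'_\QQ$ through $G^{\mathrm{ad}}$. By Lemma \ref{lem:covol} and Theorem \ref{thm:main1} we have $\log\disc(L')\le Ch(s)$. By Lemma \ref{lem:mono} and Remark \ref{rem:prime} we can choose a prime $\ell\le(\delta\,\mathrm B(s))^C$ as in Proposition \ref{prop:key} that does not divide $\disc(L')\disc(\msc R)$.

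The radical of $\msc R/\ell\msc R$ lies in the kernel of the trace form, so $\msc R/\ell\msc R$ is semisimple. Consequently every $\msc R\otimes\ZZ_\ell$-module that is free of finite rank over $\ZZ_\ell$ is projective. Saturated submodules of such a module are therefore direct summands. By lifting idempotents we also see that every submodule of its reduction lifts to a direct summand.

\emph{Step 2: the choice of $t$.} Let $\mfr h:=\Lie(G_\ell^{\mathrm{der}})$. By the facts above it is a proper subalgebra of $\mfr c\otimes\QQ_\ell$. It is not an ideal. Indeed, a complementary ideal would commute with $G_\ell$. It would thus lie in $\End(A_s)\otimes\QQ_\ell$ and commute with $\mfr c$, which is impossible. The Casimir tensor of $\mfr h$, which is a nondegenerate element of $\mfr h\otimes\mfr h$, therefore gives a Tate tensor in $L'\otimes\QQ_\ell$ that is not fixed by $G$.

Let $L''$ be the intersection of $L'\otimes\ZZ_\ell$ with the sum of the nontrivial isotypical components for $G_{\QQ_\ell}$. Projecting and scaling the Casimir tensor, we obtain a primitive Tate tensor $t\in L''$. By Step 1 the submodule $\bar U_s=\msc R\cdot(t\bmod\ell)$ lifts to a nonzero direct summand $U$ of $L''$, and $U$ is then an $\msc R$-direct summand of $L'\otimes\ZZ_\ell$. Compose a projector onto $U$ with the orthogonal projection $L_s\otimes\ZZ_\ell\to L'\otimes\ZZ_\ell$. This gives an idempotent with image $U$, and it commutes with $G$ because $\Gamma$ is dense in $G^{\mathrm{ad}}$.

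\emph{Step 3: the hypothesis of Proposition \ref{prop:key}.} Let $E:=\End_G(\mfr c)$. This is a number field of degree at most $4g^2$, and the simple factors of $\mfr c\otimes\CC_\ell$ are its eigenspaces. Choose $\tau_1\colon E\to\CC_\ell$ such that the corresponding factor acts nontrivially on $U\otimes\CC_\ell$.

Let $s'\in V_0(\Qb)$, and identify $\Lambda_{s'}$ with $\Lambda_s$ along a path. Since $s$ is generic, the Mumford--Tate group of $A_{s'}$ is contained in $G$. So $\mfr c$ is a sub-Hodge structure at $s'$ on which $E$ acts by Hodge endomorphisms, and the cocharacters $\mu_\rho$ of $A_{s'}$ factor through $G_{\CC_\ell}$. The Hodge numbers of $\mfr c$ at $s'$ are the same as at $s$. Hence there is a $\tau_0\colon E\to\Qb$ whose eigenspace is not of type $(0,0)$. The $\sigma$ with $\rho_0\sigma\tau_0=\tau_1$ form a set of measure $1/[E:\QQ]$. For these $\sigma$, Theorem \ref{thm:blasius} shows that $\mu_{\rho_0\sigma}$ has a nontrivial component in the simple factor indexed by $\tau_1$. It therefore acts nontrivially on $U\otimes\CC_\ell$. Its weights on this space sum to zero, since $G^{\mathrm{ad}}$ is semisimple, so one of them is negative. Lemma \ref{lem:strict} gives $\bar U_{s'}\not\subset\Fil^0(\bar F_{\rho_0\sigma}(A_{s'}))$. We conclude by Proposition \ref{prop:key}.
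\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Write $A=A_s$. Take $b\ge\max(C_1,C_4)$ so large that $(2\delta)^b\ge\deg D$ for all framed subvarieties, and let $V$ be as in Lemma \ref{lem:chain}. By Theorem \ref{thm:main1} we have $\delta\le\mathrm B(s)^{b'}\le\exp(c'(g)h(s))$ for a suitable $c'(g)$. The field $\QQ(s)$ contains the field of moduli of $A$, so the hypothesis excludes that $V$ has dimension $0$. Thus $\ob(x(s))>(\delta\,\mathrm B(s))^b$. Then $s$ lies in $V^\circ$, it is generic by Proposition \ref{prop:nongeneric}, and the Mumford--Tate conjecture holds for $A_s$ by Proposition \ref{prop:fake}.
\end{proof}

\begin{rem}
By \cite{CM}, the abelian varieties in Theorem \ref{thm:main2} also satisfy the integral Mumford--Tate conjecture: over a sufficiently large number field of definition, the Galois image has index in $\MT(A)(\ZZ_\ell)$ bounded independently of $\ell$.
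\end{rem}

\end{document}
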